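# Isomonodromic Deformations of Large Rank and Liouville Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the limit $N\to\infty$ of the $N\times N$ Schlesinger system with Haar-distributed unitary monodromy. The free energy $N^{-1}\log|\tau|$ tends to a multiple of the classical Liouville action, and the Hamiltonians tend to Poincaré's accessory parameters of uniformization. The movable poles fill the Teichmüller space with the density of the Weil–Petersson form. The law for the tau-divisor also holds over elliptic curves and in higher genus. The proof compares the tau-function with a twisted Selberg zeta function at the centre of its critical line. The main step is a bound for the small singular values of a Dirac operator whose limit has no spectral gap. We obtain it by integrating by parts on the moduli space of parabolic bundles.

## 1 Introduction

This paper deals with monodromy preserving equations in the limit of infinite rank. Aminov, Arthamonov, Levin, Olshanetsky and Zotov [AALOZ] obtained field theories from isomonodromy problems by replacing ${\rm SL}(N,\mathbb C)$ with a loop group or with the group of the noncommutative torus. The second case is a formal large $N$ limit of tops built from the clock and shift matrices. They left open how their construction is related to the Painlevé property.

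Behind this lies a basic question: what happens to the solutions of isomonodromy equations, and to their poles, as the rank grows? We answer it for typical unitary monodromy. The limit is indeed described by a field theory, the classical Liouville theory.

### 1.1 Schlesinger system and its poles

Take $n\ge4$ points of the sphere with $t_{n-2}=0$, $t_{n-1}=1$, $t_n=\infty$. The times $t=(t_1,\dots,t_{n-3})$ run over the universal cover $\mathcal T$ of the configuration space, which is the Teichmüller space. The monodromy of the $N\times N$ system
$$\partial_\zeta Y=A(\zeta)Y,\qquad A(\zeta)=\sum_{k<n}\frac{A_k}{\zeta-t_k}\tag{1.1}$$
is preserved by the Schlesinger equations
$$\partial_iA_k=\frac{[A_i,A_k]}{t_i-t_k}\quad(k\ne i),\qquad \partial_i\sum_{k<n}A_k=0 .$$
The Hamiltonians and the tau-function [JMU] are
$$H_i=\sum_{k\ne i,n}\frac{{\rm Tr}\,A_iA_k}{t_i-t_k}=\partial_i\log\tau .\tag{1.2}$$
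For $n=4$, $N=2$ this is Painlevé VI.

We label solutions by their monodromy. Let $\rho$ be a representation of the fundamental group of the punctured surface in $U(N)$, and let $M_k$ be the monodromy around the $k$-th point. Write the eigenvalues of $M_k$ as $e^{2\pi i\theta_{k,j}}$ with $|\theta_{k,j}|<\frac12$. The number $d(\rho)=\sum_{k,j}\theta_{k,j}$ is an integer, and the Fuchs relation is $d(\rho)=0$.

Under this condition the flat bundle $E$ of $\rho$ extends to a bundle $\bar E_t$ of degree zero, with a logarithmic connection having these exponents. When $\bar E_t$ is trivial, the connection has the form (1.1). If this happens for some $t$, then $\tau$ is holomorphic on $\mathcal T$ and vanishes exactly where $\bar E_t$ is nontrivial [Mi, Ma, Bo]. Otherwise we put $\tau=0$. The divisor $\Theta$ of $\tau$ is the set of movable poles.

The fundamental group is free, of rank $r$ say. Send its free generators to independent Haar matrices. We denote by $\mathbb P_N$ the resulting law of $\rho$, **conditioned on the Fuchs relation** $d(\rho)=0$.

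### 1.2 Uniformization as the limit of infinite rank

Let $X_t=\Gamma\backslash\mathbb H$ be the punctured surface, and let $z(\zeta)\in\mathbb H$ be the inverse of the uniformizing map. Its Schwarzian derivative is
$$\{z,\zeta\}=\sum_{k<n}\Big(\frac1{2(\zeta-t_k)^2}+\frac{c_k}{\zeta-t_k}\Big),$$
where the $c_k$ are the accessory parameters. Let $S(t)$ be the regularized Liouville action of the hyperbolic metric. Zograf and Takhtajan [ZT] proved that
$$c_i=-\frac1{2\pi}\partial_iS,\qquad \bar\partial_jc_i=\frac1{2\pi}g_{i\bar j}.\tag{1.3}$$
Here $g_{i\bar j}=\int_X\mu_i\bar\mu_j\,y^{-2}dxdy$ is the Weil–Petersson metric, and $\mu_i$ is the harmonic Beltrami differential representing $\partial_i$. Put $\omega_{WP}=\frac i2\sum g_{i\bar j}\,dt_i\wedge d\bar t_j$.

**Theorem 1.1.** *Fix $n\ge4$ and let $\rho$ have the law $\mathbb P_N$. There are real constants $C_N(\rho)$ such that, in probability as $N\to\infty$,*
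$$\boxed{\ \frac1N\log|\tau|-C_N\to-\frac{S}{48\pi},\qquad \frac{H_i}N\to\frac{c_i}{12},\qquad \frac1N[\Theta]\to\frac{\omega_{WP}}{24\pi^2}\ }\tag{1.4}$$
*The first two limits are in $L^1_{loc}(\mathcal T)$ and the third is a limit of currents. In addition, the coefficients of the rational function $\frac6N{\rm Tr}A(\zeta)^2$ converge in $L^1_{loc}(\mathcal T)$, in probability, to those of $\{z,\zeta\}$.*

Thus a typical Fuchsian system of large rank with unitary monodromy uniformizes the surface on which it is defined. Although each solution is meromorphic, no pole-free region survives in the limit.

For $n=4$, the space $\mathcal T$ is the half-plane of the elliptic modulus. A relatively compact domain $U$ with piecewise smooth boundary contains
$$\frac{N}{24\pi^2}\,{\rm Area}_{WP}(U)+o(N)$$
poles, counted as zeros of $\tau$. One sheet over $\mathbb P^1\setminus\{0,1,\infty\}$ has area $\pi^2$, so the limit measure gives it mass $1/24$.

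### 1.3 Elliptic curves and higher genus

Now let $\Sigma$ have genus $g$ and $n\ge3$ marked points, with $(g,n)\ne(0,3)$. Fix a spin structure $K^{1/2}$ on $\Sigma$. The definitions of $\mathcal T$, $X_t$, $\bar E_t$ and $\mathbb P_N$ carry over, with $r=2g+n-1$. The tau-divisor is now the divisor of the canonical section of the determinant line bundle:
$$\Theta=\{t:\ H^0(\Sigma_t,\bar E_t\otimes K^{1/2})\ne0\}.$$
For $g=0$ this is the set defined above. The case $g=1$ is that of the elliptic Schlesinger system.

**Theorem 1.2.** *For all such $(g,n)$, the currents $N^{-1}[\Theta]$ converge in probability to $\omega_{WP}/24\pi^2$.*

Both theorems rest on an estimate for the Selberg zeta function $Z(s)$ of $E\otimes K^{1/2}$, defined in Section 2.

**Theorem 1.3.** *Uniformly for $t$ in compact subsets of $\mathcal T$ and for large $N$,*
$$\mathbb P_N\Big(\big|\log Z(\tfrac12)\big|>CN\frac{(\log\log N)^2}{\log N}\Big)\le\frac C{\log N}.$$

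We make no claim for nonunitary monodromy, for $n\le2$, or for the particular nonlocal equations of [AALOZ].

### 1.4 Earlier work and method

Palmer [Pa] interpreted $\tau$ as the determinant of a Cauchy–Riemann operator. Our variation of the zeta function follows the method of Takhtajan–Zograf [TZ1] and Fay [Fa], and the coefficient in (1.4) is the one suggested by the local index theorem. The passage from potentials to zeros is the usual one for random sections [SZ]. A different relation between isomonodromy and accessory parameters, in rank two and for special solutions, is studied in [Te, LN].

The closest probabilistic results are the spectral gap theorems of Zargar and Hide for random flat bundles on cusped surfaces [Za, Hi], and the limit theorems for determinants of Laplacians [Na, GLN, JSS]. They do not control our determinant. The Dirac operator of the hyperbolic plane has positive spectral density at zero, and our finite rank operator has a kernel on the very divisor that we study.

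The same obstacle occurs for non-Hermitian random matrices [GKZ, RV, Han]. From that subject we borrow the regularized logarithmic determinant and the positivity of its complex Hessian, which go back to Brown [Br]. The new step is to integrate this Hessian over the moduli space of parabolic bundles with its Kähler metric.

The paper is organized as follows. Section 2 introduces the Dirac operator and its zeta function. In Section 3 we differentiate the zeta function with respect to the times. Section 4 bounds the small singular values, and Section 5 proves the theorems. Estimates in the cusps and facts about Haar matrices are proved in the Appendix.

## 2 Dirac Operator in a Flat Unitary Bundle

In this section and the next, $\rho$ is fixed and $d(\rho)=0$.

### 2.1 The operator

A section of $E\otimes K^{1/2}$ lifts to a vector-valued form $\psi(z)\,dz^{1/2}$ of weight one on $\mathbb H$. Its unitary multiplier $\chi$ is defined on the preimage of $\Gamma$ in ${\rm SL}(2,\mathbb R)$. We always lift elements of $\Gamma$ with positive trace. Then $|{\rm Tr}\chi(\gamma)|=|{\rm Tr}\rho(\gamma)|$, and $\chi$ does not depend on $t$. Put
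$$D=2\bar\partial,\qquad \|\psi\|^2=\int_X|\psi|^2\,\frac{dxdy}y,\qquad \|D\psi\|^2=\int_X|2\bar\partial\psi|^2\,y\,dxdy .$$
In the $k$-th cusp, normalized to width one, the Fourier frequencies of $\psi$ lie in $\frac12-\theta_{k,j}+\mathbb Z$. Their absolute values are at least
$$\delta=\min_{k,j}\big(\tfrac12-|\theta_{k,j}|\big)>0 .$$
Hence $D^*D$ and $DD^*$ have discrete spectrum; see the proof of Lemma A.1(a).

Near a puncture, $\zeta^{m-\theta}d\zeta^{1/2}$ is square integrable exactly when $m\ge0$. Therefore $\ker D=H^0(\bar E_t\otimes K^{1/2})$. The dual argument identifies the cokernel with $H^1$, and the index is zero. Choose orthonormal bases with
$$D\psi_j=\lambda_j\tilde\psi_j,\qquad D^*\tilde\psi_j=\lambda_j\psi_j,\qquad 0\le\lambda_1\le\lambda_2\le\cdots,$$
and put $m(\eta)=\#\{j:\lambda_j\le\eta\}$. Then $\Theta=\{\lambda_1=0\}$.

Off $\Theta$, the kernel $G$ of $2\pi D^{-1}$ is the Szegő kernel of $\bar E_t\otimes K^{1/2}$, written in flat frames. On the sphere it is
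$$G=\frac{Y(\zeta)^{-1}Y(\zeta')}{\zeta-\zeta'}\,\sqrt{d\zeta\,d\zeta'} .\tag{2.1}$$
Indeed, applied to a compactly supported right-hand side, this kernel produces a square integrable solution of the $\bar\partial$-equation.

### 2.2 Trace formula and zeta function

Let $h(\lambda)=\int\hat h(\ell)e^{i\lambda\ell}d\ell$ be even, and suppose that it is holomorphic and rapidly decreasing in a strip of half-width greater than $\frac12$. We use the Selberg trace formula of weight one [He, Ch. 9]; see [St] for the untwisted Dirac operator. It reads
$$\sum_jh(\lambda_j)=I(h)+\mathcal Y(\hat h)-\hat h(0)\sum_{k,j}\log(2\cos\pi\theta_{k,j}),\tag{2.2}$$
where
$$I(h)=\frac{N\,{\rm Area}(X)}{4\pi}\int_{\mathbb R}h(\lambda)\lambda\coth\pi\lambda\,d\lambda,\qquad 
\mathcal Y(\hat h)=\sum_{\{\gamma\}}\frac{\ell_0\,{\rm Tr}\chi(\gamma)}{2\sinh(\ell/2)}\,\hat h(\ell).$$
The last sum is over hyperbolic conjugacy classes, of length $\ell$ and primitive length $\ell_0$. The general formula has one more cusp term, which is proportional to $d(\rho)$ and vanishes here.

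Taking $\hat h$ with compact support shows that $m(s)=O(1+s^2)$ locally uniformly in $t$, and that the $\lambda_j$ are continuous in $t$.

For ${\rm Re}\,\eta>\frac12$ the zeta function is defined by
$$\log Z(\tfrac12+\eta)=-\mathcal Y(e^{-\eta\ell}/\ell).$$
Fix an even smooth function $\beta$, supported in $(-1,1)$ and equal to $1$ near zero, and let $R>0$. Apply (2.2) to $\hat h_\eta=e^{-\eta|\ell|}(1-\beta(\ell/R))/|\ell|$. This gives
$$\log Z(\tfrac12+\eta)=-\mathcal Y\big(e^{-\eta\ell}\beta(\ell/R)/\ell\big)-\sum_jh_\eta(\lambda_j)+I(h_\eta).$$
The right side is holomorphic for ${\rm Re}\,\eta>0$. As $\eta\downarrow0$ it converges locally uniformly on $\mathcal T\setminus\Theta$. Writing $Z=Z(\frac12)$, we obtain
$$\log Z=-\mathcal Y\big(\beta(\ell/R)/\ell\big)-\sum_j\Lambda(R\lambda_j)+I\big(\Lambda(R\,\cdot)\big).\tag{2.3}$$
Here $\Lambda$ is the Fourier transform of $(1-\beta(\ell))/|\ell|$. It equals $-2\log|\lambda|+O(1)$ near zero and decreases rapidly at infinity. The expression (2.3) is real. We set $\log Z=-\infty$ on $\Theta$.

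## 3 Zeta Function and Isomonodromic Hamiltonians

For $t\notin\Theta$ define the quadratic differential
$$T=\tfrac12(\partial_z-\partial_w)\,{\rm Tr}\Big(G(z,w)-\frac{\rm Id}{z-w}\Big)\Big|_{w=z}dz^2 .\tag{3.1}$$

**Proposition 3.1.** *On $\mathcal T\setminus\Theta$, in the direction of a harmonic Beltrami differential $\mu$,*
$$\boxed{\ \partial\log Z(\mu)=-\frac1\pi\int_X\mu\,T\ }\tag{3.2}$$

*Proof.* **Step 1. The free kernel.** Let $G_\eta$ and $G^0_\eta$ be the kernels of $2\pi D^*(DD^*+\eta^2)^{-1}$ on $X$ and on $\mathbb H$. By invariance,
$$G^0_\eta=\frac{\sigma(u)}{z-w},\qquad u=\frac{|z-w|^2}{4\,{\rm Im}z\,{\rm Im}w}.$$
In the variable $q=1/(1+u)$, the radial equation is $q(1-q)(q\sigma_q)_q=\eta^2\sigma$. Hence $\sigma$ is the multiple of $q^\eta\,{}_2F_1(\eta,\eta;2\eta+1;q)$ that equals $1$ at $q=1$. For real $\eta>0$ we have $0<\sigma\le1$, and $\sigma\to1$ as $\eta\downarrow0$.

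On functions of $s=\log y$ alone, $D$ is $i\partial_s$. Thus $D^*(DD^*+\eta^2)^{-1}$ acts on them by the kernel $-\frac i2\,{\rm sgn}(s-s')e^{-\eta|s-s'|}$. Comparing this with the integral of $G^0_\eta$ along a horocycle gives
$$\int_0^\pi\sigma\Big(\frac{\sinh^2(\ell/2)}{\sin^2\vartheta}\Big)d\vartheta=\pi e^{-\eta\ell}.\tag{3.3}$$

**Step 2. Large $\eta$.** Define $T_\eta$ by (3.1), with $G_\eta-G^0_\eta$ in the bracket. For large real $\eta$, the kernel $G_\eta$ is the Poincaré series of $G^0_\eta$. Since $\mu$ decays exponentially in the cusps, we may unfold $\int\mu T_\eta$ into a sum over conjugacy classes.

For a parabolic element $z\mapsto z+m$, the term depends only on $y$. Its integral against $\mu$ vanishes, because $\mu$ has no zero Fourier mode.

For a hyperbolic element $z\mapsto e^\ell z$, differentiate $e^{\ell/2}G^0_\eta(z,e^\ell w)$. The resulting term is
$${\rm Tr}\chi(\gamma)\,\frac{\cosh(\ell/2)}{4\sinh^2(\ell/2)}\,\frac{u\sigma'(u)-\sigma(u)}{z^2},\qquad u=\frac{\sinh^2(\ell/2)}{\sin^2\vartheta},\quad \vartheta=\arg z .$$
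Write $\mu=y^2\bar\phi$, and let $\phi_0z^{-2}$ be the dilation invariant part of the quadratic differential $\phi$. Only this part contributes on the annulus $1<|z|<e^{\ell_0}$. Gardiner's formula gives
$$\partial\ell_0(\mu)=\frac1\pi\int\mu z^{-2}=\tfrac12\ell_0\bar\phi_0 .$$
Integrating $\sigma\cos2\vartheta$ by parts, we also find
$$\int_0^\pi(u\sigma'-\sigma)\sin^2\vartheta\,d\vartheta=\int_0^\pi\big(u\sigma'-\tfrac12\sigma\big)d\vartheta .$$
Together with (3.3), these formulas show that the class of $\gamma$ contributes
$$\pi\,{\rm Tr}\chi(\gamma)\,\partial\ell_0(\mu)\,\frac d{d\ell}\frac{e^{-\eta\ell}}{2\sinh(\ell/2)} .$$
Comparison with the termwise derivative of the series for $\log Z$ yields
$$\partial\log Z(\tfrac12+\eta)(\mu)=-\frac1\pi\int_X\mu T_\eta .\tag{3.4}$$

**Step 3. Continuation to $\eta=0$.** Let $t$ vary in a compact subset of $\mathcal T\setminus\Theta$. Let $\eta$ vary in a compact subset of the right half-plane, or in $(0,1]$. Then the operators with kernel $G_\eta$ are uniformly bounded, and so are those with kernel $G^0_\eta$ on discs of bounded radius.

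At height $y$ in a cusp, consider an embedded disc of radius $c/y$. On it, $G_\eta-G^0_\eta$ solves a homogeneous elliptic equation in each variable. Interior estimates bound $T_\eta$ by a fixed power of $y$. They also show that $T_\eta\to T$ locally uniformly as $\eta\downarrow0$.

Both sides of (3.4), as distributions in $t$, are therefore holomorphic for ${\rm Re}\,\eta>0$. Dominated convergence gives (3.2). ∎

Put
$$\epsilon_k=\frac12\sum_j\theta_{k,j}^2-\frac N{24}.$$

**Corollary 3.2.** *For $g=0$ there are smooth forms $b_k$ on $\mathcal T$, independent of $N$ and $\rho$, such that off $\Theta$*
$$\partial\log Z=\partial\log\tau+\frac N{24\pi}\partial S+\sum_k\epsilon_kb_k .\tag{3.5}$$

*Proof.* Expand (2.1) at the diagonal, and use
$$\frac{\sqrt{z'(\zeta)z'(\zeta')}}{z(\zeta)-z(\zeta')}=\frac1{\zeta-\zeta'}+\frac{\zeta-\zeta'}{12}\{z,\zeta\}+\cdots .$$
This gives
$$T=\Big(\frac12{\rm Tr}A^2-\frac N{12}\{z,\zeta\}\Big)d\zeta^2 .$$
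The double pole at $t_k$ has coefficient $\epsilon_k$. The residue at $t_i$ is $H_i-Nc_i/12$.

Let $q_k$ be the quadratic differential with a double pole of coefficient one at $t_k$, at most simple poles at the other marked points, and zero residues at $t_1,\dots,t_{n-3}$. Put $b_k(\mu)=-\frac1\pi\int\mu q_k$. This form is smooth in $t$: it is the pairing with the cusp form obtained from $q_k$ by subtracting a weight four Eisenstein series.

For a differential $q$ with simple poles, $-\frac1\pi\int\mu_iq={\rm Res}_{t_i}q$. Apply this to $T-\sum\epsilon_kq_k$, and use (1.2) and (1.3). ∎

**Corollary 3.3.** *In any genus, suppose that $\Theta\neq\mathcal T$. Locally on $\mathcal T$ there are smooth forms $\beta_k$, independent of $N$ and $\rho$, such that*
$$\frac i{2\pi}\partial\bar\partial\log Z=[\Theta]-\frac N{24\pi^2}\,\omega_{WP}+\sum_k\epsilon_k\beta_k\tag{3.6}$$
*as currents.*

*Proof.* In a local coordinate $\zeta$ we have $T=\hat T-\frac N{12}\{z,\zeta\}$, where $\hat T$ is defined by (3.1) in that coordinate. The Szegő kernel is holomorphic in $t\notin\Theta$, so the same is true of $\hat T$. At the $k$-th marked point, $\hat T$ has a double pole with coefficient $\frac12\sum_j\theta_{k,j}^2$.

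By Riemann–Roch we can choose, locally and holomorphically in $t$, a projective connection $\mathcal P$ with the same double poles as $\{z,\zeta\}$. We can also choose differentials $q_k$ with double poles as above. Then
$$T=\Big(\hat T-\frac N{12}\mathcal P-\sum\epsilon_kq_k\Big)-\frac N{12}\big(\{z,\zeta\}-\mathcal P\big)+\sum\epsilon_kq_k .$$
Under the pairing (3.2), the first bracket defines a holomorphic one-form off $\Theta$.

For the second bracket we use Ahlfors' variational formula, which underlies (1.3) and holds in any genus; see [ZT, TZ1]. For $\mu=y^2\bar\phi$, the derivative of $\{z,\zeta\}d\zeta^2$ in the direction $\bar\mu$ is $-\phi/2$. This proves (3.6) off $\Theta$, with $\beta_k=-\frac i{2\pi}\bar\partial b_k$.

Near a point of $\Theta$, represent the complex structures by Beltrami differentials that are holomorphic in $t$ and vanish near the punctures. Up to uniformly equivalent norms, $D_t$ becomes a holomorphic Fredholm family between fixed spaces. Its Schur complement is a finite square matrix $\mathsf m(t)$, and $\det\mathsf m$ is a local equation of $\Theta$.

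The product of the small singular values of $D_t$ is comparable to $|\det\mathsf m|$. By (2.3), the function $\log Z-\log|\det\mathsf m|^2$ is therefore locally bounded. Off $\Theta$, its complex Hessian is the restriction of a smooth form. After adding $C|t|^2$ it extends to a bounded plurisubharmonic function, whose Hessian has no mass on $\Theta$. The Poincaré–Lelong formula completes the proof. ∎

## 4 Small Singular Values

From now on $N$ is large and $L=\log N$. The constants $c,C$ depend only on $(g,n)$ and on a compact set of values of $t$.

Extend the height in the cusps to a smooth function $y\ge1$ on $X$. Pointwise norms and integrals refer to the hyperbolic metric. The symbol $\|\cdot\|_{op}$ denotes the operator norm in a fibre.

### 4.1 Typical monodromy

Let $U_1,\dots,U_r$ be the images of the free generators. Let $\nu(\rho)$ be the norm of
$$\frac1{2r}\sum_l({\rm Ad}\,U_l+{\rm Ad}\,U_l^{-1})$$
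on traceless matrices, with the Hilbert–Schmidt inner product. Define an event $\mathcal G$, independent of $t$, by three conditions.

- **(G1)** For each $k$, every arc $J\subset\mathbb R/\mathbb Z$ contains at most $L(1+N|J|)$ of the $\theta_{k,j}$, and their mutual distances in $\mathbb R/\mathbb Z$ are at least $N^{-5}$. Moreover, $\delta\ge N^{-2}L^{-1}$.
- **(G2)** $|{\rm Tr}\rho(\gamma)|\le\sqrt N$ for every nontrivial reduced word $\gamma$ of length at most $N^{1/4}$.
- **(G3)** $\nu(\rho)\le0.85$.

By Lemma B.1,
$$\mathbb P_N(\mathcal G)\ge1-C/L,\qquad \mathbb P_N(\nu>0.85)\le e^{-cN}.\tag{4.1}$$

**Proposition 4.1.** *There is a constant $K$ such that, for $N^{-2}\le\eta\le L^{-K}$,*
$$\boxed{\ \mathbb E_N\big[\mathbf 1_{\mathcal G}\,m(\eta)^2\big]\le L^KN^2\eta^2\ }\tag{4.2}$$

The proof occupies the rest of this section.

### 4.2 Laplacian on the moduli space

Fix $t$, and fix conjugacy classes of the $M_k$ satisfying (G1) and the Fuchs relation. Let $\mathcal N$ be the moduli space of irreducible unitary representations with these classes. It is the moduli space of stable parabolic bundles. We use two known facts.

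**The measure.** Haar measure, conditioned on the classes, projects to the normalized symplectic volume of $\mathcal N$ [AMW].

**The Kähler structure** [TZ2]. The holomorphic tangent space at $\rho$ is the space of square integrable harmonic $(0,1)$-forms $a$ with values in ${\rm End}E$. Its $L^2$ metric is Kähler, and the Kähler form is the symplectic form. The operators $\bar\partial+a$, for small $a$, give a holomorphic chart.

The flat metric for $\bar\partial+\varepsilon a$, normalized to determinant one, has the expansion
$$h_\varepsilon=1+|\varepsilon|^2v_a+(\text{terms in }\varepsilon^2,\bar\varepsilon^2)+O(|\varepsilon|^3),\qquad \Delta v_a=c_0(aa^*-a^*a).\tag{4.3}$$
Here $\Delta\geq0$ is the Laplacian on ${\rm End}E$, the section $v_a$ is bounded and traceless, and $c_0$ is an absolute constant. This follows by expanding the flatness equation. There is no linear term because $a$ is harmonic.

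The expansion is uniform in the cusps. To see this, seek $\log h_\varepsilon$ among traceless sections that are, in each cusp, a parallel section plus an exponentially decaying one. For a small enough rate of decay and irreducible $\rho$, the Laplacian of the cylindrical metric maps this space isomorphically onto the decaying traceless sections. The implicit function theorem shows that $h_\varepsilon$ and $\bar\partial h_\varepsilon$ are smooth in $\varepsilon$ in the supremum norm.

Put $x_j=\lambda_j^2$, and define a smooth function on $\mathcal N$ by
$$F={\rm Tr}\,\varphi(D^*D),\qquad \varphi(x)=-\int_1^\infty e^{-sx-(s-1)\eta^2}\frac{ds}s .$$
Also put
$$f(x)=x\varphi'(x)=\frac{xe^{-x}}{x+\eta^2}.$$
Let $a_\alpha$ be an orthonormal basis of the holomorphic tangent space. The Kähler Laplacian $\Delta_{\mathcal N}$ is the sum of the derivatives $\partial_\varepsilon\partial_{\bar\varepsilon}$ along the directions $a_\alpha$. Write
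$$B_\pm=\sum_\alpha(a_\alpha a_\alpha^*\pm a_\alpha^*a_\alpha),\qquad Q=\sum_je^{-x_j}\big(|\psi_j|^2+|\tilde\psi_j|^2\big).$$

**Lemma 4.2.** *Let $f^{[1]}(x,x')=(f(x)-f(x'))/(x-x')$, and let $J$ be the diagonal of the kernel of $f(DD^*)-f(D^*D)$. Then*
$$\Delta_{\mathcal N}F=4\sum_\alpha\sum_{i,j}f^{[1]}(x_i,x_j)\,|\langle a_\alpha\psi_j,\tilde\psi_i\rangle|^2+c_0\int_X{\rm Tr}\big(J\,\Delta^{-1}B_-\big).\tag{4.4}$$

*Proof.* The deformed operator is unitarily equivalent to $h_\varepsilon^{1/2}(D+2\varepsilon a)h_\varepsilon^{-1/2}$. This is a smooth bounded perturbation of $D$. Since $\varphi$ is a superposition of heat kernels, Duhamel's formula justifies differentiation under the trace.

For the family $D+\varepsilon b$, the $\varepsilon$-derivative is ${\rm Tr}\,\varphi'(D^*D)D^*b$. Differentiating this in $\bar\varepsilon$ gives
$$\sum_{i,j}\big(\varphi'(x_j)+x_i(\varphi')^{[1]}(x_i,x_j)\big)|b_{ij}|^2=\sum_{i,j}f^{[1]}(x_i,x_j)|b_{ij}|^2,$$
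where $b_{ij}=\langle b\psi_j,\tilde\psi_i\rangle$.

By (4.3), the metric contributes the first variation of $F$ along $\frac12(v_aD-Dv_a)$. This equals ${\rm Tr}\,v_a\big(f(DD^*)-f(D^*D)\big)$. Now sum over $a=a_\alpha$. ∎

### 4.3 Lower bound for the Laplacian

**Lemma 4.3.** *There is a constant $K_1$ such that, if $\nu(\rho)\le0.9$ and $\eta\le L^{-K_1}$, then*
$$\Delta_{\mathcal N}F\ge L^{-K_1}\eta^{-2}m(\eta)^2-L^{K_1}N^2 .\tag{4.5}$$

*Proof.* Lemmas A.1 and A.2 give
$$Q\le \frac{CL(N+y)}{(1+\delta y)^2},\qquad \|B_\pm\|_{op}\le CL(N+y)e^{-y/N^5},\qquad \Delta\ge c\ \text{ on }({\mathbb C}\,{\rm Id})^\perp .\tag{4.6}$$
We will use repeatedly the bound
$$\int_X\frac{(N+y)^2}{(1+\delta y)^2}\le C\big(N^2+\delta^{-1}\big)\le CLN^2 .\tag{4.7}$$

**Step 1. The metric term.** The trace norm of $J$ in each fibre is at most $Q$. Since $B_-$ is traceless, we may write $\Delta^{-1}B_-=\int_0^\infty e^{-s\Delta}B_-\,ds$.

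The heat kernel of ${\rm End}E$ is a Poincaré series with positive scalar coefficients and unitary conjugations. Hence $\|e^{-s\Delta}B_-\|_{op}$ is bounded by the scalar heat flow of $\|B_-\|_{op}$. The function $y$ is harmonic high in the cusps, so its scalar heat flow is at most $y+Cs$. Therefore
$$\|e^{-s\Delta}B_-\|_{op}\le CL(N+y+s).$$
By (4.7), the range $s\le C'L$ contributes $O(L^4N^2)$ to (4.4).

By (4.6), the $L^2$ norms of $B_-$ and $J$ are at most $N^C$. The spectral gap then bounds the remaining range by $N^Ce^{-cC'L}$. This is at most one if $C'$ is a sufficiently large constant.

**Step 2. The negative part.** The product rule for divided differences gives
$$f^{[1]}(x,x')\ge\frac{\mathbf 1_{\{x,x'\le\eta^2\}}}{4e\,\eta^2}-e^{-x}-e^{-x'} .$$
By Parseval's identity, the last two terms contribute at least
$$-C\int_X\|B_+\|_{op}\,Q\ \ge\ -CL^3N^2 .$$

Put $m=m(\eta)$, and let $\Pi$ be the orthogonal projection onto harmonic forms. Consider the ${\rm End}E$-valued $(0,1)$-forms $\omega_{ij}=\tilde\psi_i\otimes\psi_j^*$. We have proved
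$$\Delta_{\mathcal N}F\ge c\,\eta^{-2}\sum_{i,j\le m}\|\Pi\omega_{ij}\|^2-CL^4N^2 .\tag{4.8}$$

**Step 3. The forms $\omega_{ij}$ are almost harmonic.** For a compactly supported section $\phi$ of ${\rm End}E$,
$$2\langle(\bar\partial\phi)\psi_j,\tilde\psi_i\rangle=\lambda_i\langle\phi\psi_j,\psi_i\rangle-\lambda_j\langle\phi\tilde\psi_j,\tilde\psi_i\rangle .$$
Thus, for $i,j\le m$,
$$|\bar\partial^*\omega_{ij}|\le C\eta\big(|\psi_i||\psi_j|+|\tilde\psi_i||\tilde\psi_j|\big).$$
The spectral gap gives $\|(1-\Pi)\omega\|\le C\|\bar\partial^*\omega\|$. Consequently
$$\sum_{i,j\le m}\|(1-\Pi)\omega_{ij}\|^2\le C\eta^2\int_XQ^2\le CL^3\eta^2N^2 .\tag{4.9}$$

**Step 4. The left and right singular vectors overlap.** Suppose that $m>0$, and put
$$P=\sum_{j\le m}|\psi_j|^2,\qquad \tilde P=\sum_{j\le m}|\tilde\psi_j|^2 .$$
We claim that
$$\sum_{i,j\le m}\|\omega_{ij}\|^2=c\int_XP\tilde P\ge L^{-C}m^2 .\tag{4.10}$$

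Choose concentric hyperbolic discs $V\Subset V'\Subset V''$ in $\mathbb H$. Let $V$ cover the compact part $\{y\le3\}$, and let the radius of $V'$ be three times that of $V$. On $V''$ consider the Hilbert space valued function $\Psi=m^{-1/2}(\psi_j)_{j\le m}$. By Lemma A.1(c), for $\eta\le L^{-2}$,
$$\|\Psi\|_{L^2(V)}\ge c/L,\qquad \|\Psi\|_{L^2(V'')}\le C,\qquad \|\bar\partial\Psi\|_{L^2(V'')}\le C\eta .$$
Subtracting the Cauchy transform of $\bar\partial\Psi$ gives a holomorphic function $\Psi_0$ with $\|\Psi-\Psi_0\|_{L^2(V'')}\le C\eta$.

The function $\log|\Psi_0|$ is subharmonic and at most $C$ on $V'$. At some point of $V$ it is at least $-C\log L$. The submean inequality at that point yields
$$\int_V\big|\log|\Psi_0|\big|\le C\log L .$$
Hence $|\Psi_0|\ge L^{-C_1}$ outside one eighth of the area of $V$, for a constant $C_1$. None of these constants depends on the dimension of the target.

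If $\eta\le L^{-C_1-1}$, Chebyshev's inequality gives $P\ge cL^{-2C_1}m$ on three quarters of $V$. The same argument, with antiholomorphic functions, applies to $\tilde P$. Both bounds hold on half of $V$, which proves (4.10).

Combining (4.8), (4.9) and (4.10) gives (4.5). ∎

*Proof of Proposition 4.1.* Let $\kappa$ be the continuous function of $\nu$ that equals $1$ for $\nu\le0.85$, vanishes for $\nu\ge0.9$, and is linear in between. It has compact support in $\mathcal N$, since $\nu=1$ at reducible representations.

A unit tangent vector $a$ changes the flat connection by $a-a^*$, which is bounded on compact subsets of $X$. Hence $|\nabla\kappa|\le C$. Also $f(x)/\sqrt x\le e^{-x}/(2\eta)$, and so
$$|\nabla F|\le C\eta^{-1}\|Q\|_{L^2}\le N^C .$$
Integration by parts with respect to the normalized Kähler volume gives
$$\Big|\int_{\mathcal N}\kappa\,\Delta_{\mathcal N}F\Big|\le N^C\,{\rm vol}\{\nu\ge0.85,\ \nabla\kappa\ne0\}\le N^C\,{\rm vol}\{\nu>0.85\}.$$
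The last inequality holds because $\nabla\kappa=0$ almost everywhere on a level set of $\kappa$.

Multiply (4.5) by $\kappa$ and integrate over $\mathcal N$. Then average over the conjugacy classes satisfying (G1), with their distribution under $\mathbb P_N$. By (4.1), the term containing $\Delta_{\mathcal N}F$ is exponentially small. This proves (4.2) with $K=2K_1+1$. ∎

## 5 Limit of Infinite Rank

### 5.1 Proof of Theorem 1.3

Put $R=L/10$ and work on the event $\mathcal G$.

There are at most $Ce^R$ hyperbolic classes of length at most $R$. Each corresponding geodesic meets a fixed compact set and stays below height $Ce^R$. It therefore crosses at most $CRe^R$ sides of a fixed ideal fundamental polygon. Its word length is at most $N^{1/4}$, so (G2) gives
$$|\mathcal Y(\hat h)|\le CN^{3/5}\sup_{\ell\ge{\rm sys}(X)}|\hat h(\ell)|\qquad\text{if }\ {\rm supp}\,\hat h\subset[-R,R].\tag{5.1}$$

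Splitting the exponents according to whether $\frac12-|\theta|\ge1/L$, we obtain from (G1)
$$\sum_{k,j}|\log(2\cos\pi\theta_{k,j})|\le CN\log L .$$
Choose an even $h_0\ge\mathbf 1_{[-1,1]}$ with $\hat h_0\in C_c^\infty(-1,1)$. Applying (2.2) to $h_0(\lambda/s)$ gives
$$m(s)\le CN(s+s^2)\log L\qquad(s\ge1/R).\tag{5.2}$$

Now use (2.3). Its first term is $O(N^{3/5})$ and its last term is $O(N/L)$. Put $\eta_0=L^{-K-3}$, and divide the singular values into three ranges.

1. **$\lambda_j\ge1/R$.** By (5.2) and the decay of $\Lambda$, these contribute $O(N\log L/L)$.
2. **$\eta_0\le\lambda_j<1/R$.** There are $O(N\log L/L)$ of these, and each contributes $O(\log L)$.
3. **$\lambda_j<\eta_0$.** Apply Proposition 4.1 at $\eta=N^{-2}$ and at $\eta=\eta_0$. Outside an event of probability $C/L$, we have $\lambda_1>N^{-2}$ and $m(\eta_0)\le N/L^2$. Each term is then $O(L)$, so their sum is $O(N/L)$.

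Together with (4.1), this proves the theorem. ∎

Since $\Lambda(\lambda)\ge-C(1+|\lambda|)^{-3}$, the same computation gives a deterministic upper bound:
$$\log Z\le CN\log L/L\qquad\text{on }\mathcal G,\ \text{ locally uniformly in }t.\tag{5.3}$$

### 5.2 Proofs of Theorems 1.2 and 1.1

Theorem 1.3, applied at one point, shows that $\Theta\ne\mathcal T$ with probability tending to one.

The Fourier coefficients of $\theta^2$ on $[-\frac12,\frac12]$ are $O(l^{-2})$, and its mean is $\frac1{12}$. Applying (G2) to the powers of $M_k$ therefore gives
$$\epsilon_k=O(N^{3/4})\qquad\text{on }\mathcal G .\tag{5.4}$$

By (3.6), the functions $N^{-1}\log Z$ become plurisubharmonic after adding a fixed smooth local potential. By (5.3) they are locally uniformly bounded above. By Theorem 1.3 and Fubini's theorem they converge to zero locally in measure, in probability.

A sequence of plurisubharmonic functions that is locally uniformly bounded above, and converges in measure to a finite function, converges in $L^1_{loc}$. Its first derivatives then also converge in $L^1_{loc}$ [Hö, §3.2]. Hence
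$$N^{-1}\log Z\to0\quad\text{in }L^1_{loc}(\mathcal T),\ \text{ in probability}.\tag{5.5}$$
Divide (3.6) by $N$ and use (5.4) and (5.5). This proves Theorem 1.2.

Let $g=0$. By (3.5) and (5.4), the real function
$$\log Z-\log|\tau|^2-\frac N{24\pi}S$$
has gradient $O(N^{3/4})$ off $\Theta$, locally uniformly on $\mathcal T$. Almost every line segment avoids $\Theta$. The function therefore differs from a constant by $O(N^{3/4})$ on compact sets, and (5.5) gives the first limit in (1.4).

The functions $N^{-1}\log|\tau|$ are plurisubharmonic, so their first derivatives converge as well. By (1.2) and (1.3), this is the second limit. The third follows by applying $\frac i\pi\partial\bar\partial$ to the first and using (1.3).

Finally, (5.4) gives the convergence of the double pole coefficients of $\frac6N{\rm Tr}A^2$, including the one at infinity. The residues at $0$ and $1$ are determined linearly by these and by the other residues. This completes the proof of Theorem 1.1. ∎

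## 6 Appendix

### Appendix A: Estimates in the cusps

**Lemma A.1.** *Assume (G1). Then:*

(a) $Q\le CL(N+y)(1+\delta y)^{-2}$;

(b) $\|B_\pm\|_{op}\le CL(N+y)e^{-y/N^5}$;

(c) $\|\psi\|\le CL\big(\|D\psi\|+\|\psi\|_{L^2(y\le3)}\big)$, *and likewise for $D^*$.*

*Proof.* On the compact part, $Q$ and $\|B_\pm\|_{op}$ are $O(N)$, by the Poincaré series and the submean inequality respectively. It remains to consider $y\ge2$.

(a) Write the heat kernel as a Poincaré series. The free kernel is bounded by $C(1+u)^{-2}$. Summing first over translations, the elements outside the stabilizer $\Gamma_\infty$ of the cusp contribute at most
$$CNy^{-1}\sum_{1\ne\gamma\in\Gamma_\infty\backslash\Gamma}({\rm Im}\,\gamma z)^2\le CNy^{-2}.$$

For the translation by $l$, the free kernel is $\Phi(l/y)$ for a fixed Schwartz function $\Phi$. Poisson summation bounds the contribution of the stabilizer by
$$Cy\sum_\xi(1+|\xi|y)^{-4},$$
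where $\xi$ runs over the cusp frequencies with multiplicity. All these frequencies satisfy $|\xi|\ge\delta$. An interval of length $1/y$ contains at most $L(1+N/y)$ of them. This proves (a).

Without (G1), the same argument shows that the heat kernel has finite trace whenever $\delta>0$.

(b) Work in an eigenbasis of $M_k$. The $(i,j)$ entry of $a^*$ is a sum of modes $e^{2\pi i\xi z}dz$. Here $\xi>0$ belongs to the class of the corresponding difference of exponents modulo $\mathbb Z$. In particular, $\xi\ge N^{-5}$.

These modes are orthogonal on $\{y>1\}$, with squared norms proportional to $e^{-4\pi\xi}/\xi$. Evaluation of the entry at height $y$ is thus a functional of squared norm at most
$$k_{ij}=Cy^2\sum_\xi\xi e^{-4\pi\xi(y-1)} .$$
Different entries are orthogonal. Bessel's inequality bounds $\|B_\pm\|_{op}$ by a constant times the largest row or column sum of $(k_{ij})$. Counting frequencies as in (a) proves (b).

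(c) First let $\psi$ have compact support in $\{y>1\}$. On the Fourier mode of frequency $\xi$, we must compare $\psi_\xi$ with $y(\psi_\xi'+2\pi\xi\psi_\xi)$ in $L^2(dy/y)$. Solve this first order equation from $y=1$ if $\xi>0$, and from infinity if $\xi<0$.

The solution kernel is bounded by $e^{-2\pi|\xi||y-y'|}$. Its row and column integrals against $dy/y$ are at most $C+\log^+(1/|\xi|)\le CL$. Schur's test gives $\|\psi\|\le CL\|D\psi\|$. A cutoff proves (c). The case of $D^*$ is the complex conjugate statement for the dual bundle. ∎

**Lemma A.2.** *If $\nu(\rho)\le0.9$, then $\Delta\ge c$ on the orthogonal complement of the constant scalar sections of ${\rm End}E$.*

*Proof.* For scalar sections this is the spectral gap of $X$.

Let $\phi$ be traceless. Lift it to $\mathbb H$, and let $\phi_0$ be its mean on a fixed disc. Equivariance and the Poincaré inequality on a larger disc give
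$$|{\rm Ad}(U_l)\phi_0-\phi_0|\le C\|d\phi\| .$$
Since $\nu\le0.9$, it follows that $|\phi_0|\le C\|d\phi\|$. The Poincaré inequality now bounds $\phi$ on the compact part. In the cusps, apply Hardy's inequality to a cutoff of $|\phi|$. Thus $\|\phi\|\le C\|d\phi\|$. ∎

### Appendix B: Haar unitary matrices

Let $\mathbb P$ be Haar measure on $U(N)^r$, with the Hilbert–Schmidt metric. We use three standard facts.

- The Poincaré constant is $O(1/N)$. A $1$-Lipschitz function deviates from its mean by more than $s$ with probability at most $2e^{-cNs^2}$ [MM].
- The Ricci curvature is nonnegative. Hence the Cheeger constant is at least $c\sqrt N$, by the dimension-free Buser inequality [Le].
- The $l$-point correlation function of the exponents of one Haar matrix is at most $N^l$. This follows from its determinantal form and Hadamard's inequality.

Since $n\ge3$, any two of the $M_k$ are independent Haar matrices.

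**Lemma B.1.** *We have $\mathbb P(d=0)\ge c/N$, and the estimates (4.1) hold.*

*Proof.* **The Fuchs relation.** Complex conjugation preserves $\mathbb P$ and changes the sign of $d$. We may assume that $\mathbb P(d=0)\le\frac14$. Then $\mathcal A=\{d\ge1\}$ has measure between $\frac38$ and $\frac12$.

For $\varepsilon\le N^{-1/2}$, the $\varepsilon$-neighbourhood of $\mathcal A$ exceeds $\mathcal A$ in measure by at least $c\varepsilon\sqrt N$. The integer $d$ changes by one when an eigenvalue crosses $-1$. A point of this neighbourhood with $d\le-1$ must therefore have at least two eigenvalues, among those of all the $M_k$, within $C\varepsilon$ of $-1$. This has probability at most $CN^2\varepsilon^2$. Hence
$$\mathbb P(d=0)\ge c\varepsilon\sqrt N-CN^2\varepsilon^2 .$$
Take $\varepsilon$ to be a small constant times $N^{-3/2}$. This proves the first claim.

It now suffices to show that (G1) and (G2) fail with $\mathbb P$-probability $O(1/(NL))$, and that (G3) fails with exponentially small probability.

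**Condition (G1).** An arc of length $1/N$ contains at least $l$ exponents with probability at most $1/l!$. Take $l=\lceil L/2\rceil$ and use a union bound over $N$ such arcs. This gives the counting condition outside a set of probability smaller than any power of $N$.

A gap smaller than $N^{-5}$ has probability $O(N^{-3})$. The event $\delta<N^{-2}L^{-1}$ has probability $O(1/(NL))$.

**Condition (G2).** Let ${\rm tr}=N^{-1}{\rm Tr}$. Let $e_l$ be the maximum of $|\mathbb E\,{\rm tr}\,w|$ over nontrivial reduced words of length at most $l$, with $e_0=0$. For such a word, ${\rm tr}\,w$ is $l/\sqrt N$-Lipschitz. Its variance is therefore at most $Cl^2/N^2$.

We may assume that $w$ is cyclically reduced and, after inversion and rotation, begins with a generator $U$. Invariance of Haar measure gives the Schwinger–Dyson identity
$$\sum_{w=w_1Uw_2}\mathbb E\,[{\rm tr}\,w_1\;{\rm tr}(Uw_2)]=\sum_{w=w_1U^{-1}w_2}\mathbb E\,[{\rm tr}(w_1U^{-1})\;{\rm tr}\,w_2] .$$
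The term with empty $w_1$ is $\mathbb E\,{\rm tr}\,w$. In every other term, both words are nontrivial and shorter than $w$. Thus
$$e_l\le l\,(e_{l-1}^2+Cl^2/N^2).$$
By induction, $e_l\le2Cl^3/N^2$ for $l\le N^{1/4}$.

Concentration now gives $\mathbb P(|{\rm tr}\,w|>N^{-1/2})\le Ce^{-c\sqrt N}$ for each such word. There are at most $e^{CN^{1/4}}$ of them, so a union bound applies.

**Condition (G3).** By [Has, BC], $\nu$ converges in probability to $\sqrt{2r-1}/r$. This is less than $0.8$, since $r\ge3$. The function $\nu$ has Lipschitz constant $O(1)$, so concentration gives $\mathbb P(\nu>0.85)\le e^{-cN}$. ∎

## References

[AALOZ] G. Aminov, S. Arthamonov, A. Levin, M. Olshanetsky, A. Zotov, *Painlevé field theory*, preprint ITEP-TH-53/12 (2013).

[AMW] A. Alekseev, E. Meinrenken, C. Woodward, *Duistermaat–Heckman measures and moduli spaces of flat bundles over surfaces*, Geom. Funct. Anal. 12 (2002).

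[BC] C. Bordenave, B. Collins, *Strong asymptotic freeness for independent uniform variables on compact groups associated to nontrivial representations*, Invent. Math. 237 (2024).

[Bo] A. Bolibruch, *On the tau function for the Schlesinger equation of isomonodromic deformations*, Math. Notes 74 (2003).

[Br] L. Brown, *Lidskii's theorem in the type II case*, in Geometric Methods in Operator Algebras (1986).

[Fa] J. Fay, *Kernel functions, analytic torsion, and moduli spaces*, Mem. Amer. Math. Soc. 464 (1992).

[GKZ] A. Guionnet, M. Krishnapur, O. Zeitouni, *The single ring theorem*, Ann. of Math. 174 (2011).

[GLN] R. Gross, G. Lachman, A. Nachmias, *Determinants of Laplacians on converging hyperbolic surfaces*, arXiv:2601.00338.

[Han] Y. Han, *Brown measure convergence for the spectrum of polynomials in Ginibre matrices*, arXiv:2606.01664.

[Has] M. Hastings, *Random unitaries give quantum expanders*, Phys. Rev. A 76 (2007).

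[He] D. Hejhal, *The Selberg trace formula for PSL(2,R)*, Vol. 2, Lecture Notes in Math. 1001 (1983).

[Hi] W. Hide, *Effective lower bounds for spectra of random covers and random unitary bundles*, arXiv:2305.04584.

[Hö] L. Hörmander, *Notions of Convexity*, Birkhäuser (1994).

[JMU] M. Jimbo, T. Miwa, K. Ueno, *Monodromy preserving deformation of linear ordinary differential equations with rational coefficients I*, Physica D 2 (1981).

[JSS] J. Jorgenson, L. Smajlović, P. Spilioti, *Asymptotics of the spectral determinant of the weighted Laplacian for a sequence of compact Riemann surfaces of infinitely growing volume*, arXiv:2607.26779.

[Le] M. Ledoux, *Spectral gap, logarithmic Sobolev constant, and geometric bounds*, Surv. Differ. Geom. IX (2004).

[LN] M. Lencsés, F. Novaes, *Classical conformal blocks and accessory parameters from isomonodromic deformations*, arXiv:1709.03476.

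[Ma] B. Malgrange, *Sur les déformations isomonodromiques I*, Progr. Math. 37 (1983).

[Mi] T. Miwa, *Painlevé property of monodromy preserving deformation equations and the analyticity of τ functions*, Publ. RIMS 17 (1981).

[MM] E. Meckes, M. Meckes, *Spectral measures of powers of random matrices*, Electron. Commun. Probab. 18 (2013).

[Na] F. Naud, *Determinants of Laplacians on random hyperbolic surfaces*, J. Anal. Math. 151 (2023).

[Pa] J. Palmer, *Determinants of Cauchy–Riemann operators as τ-functions*, Acta Appl. Math. 18 (1990).

[RV] M. Rudelson, R. Vershynin, *Invertibility of random matrices: unitary and orthogonal perturbations*, J. Amer. Math. Soc. 27 (2014).

[St] R. Stan, *The Selberg trace formula for spin Dirac operators on degenerating hyperbolic surfaces*, arXiv:2212.11793.

[SZ] B. Shiffman, S. Zelditch, *Distribution of zeros of random and quantum chaotic sections of positive line bundles*, Comm. Math. Phys. 200 (1999).

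[Te] J. Teschner, *Classical conformal blocks and isomonodromic deformations*, arXiv:1707.07968.

[TZ1] L. Takhtajan, P. Zograf, *A local index theorem for families of $\bar\partial$-operators on punctured Riemann surfaces and a new Kähler metric on their moduli spaces*, Comm. Math. Phys. 137 (1991).

[TZ2] L. Takhtajan, P. Zograf, *The first Chern form on moduli of parabolic bundles*, Math. Ann. 341 (2008).

[Za] M. Zargar, *Random flat bundles and equidistribution*, arXiv:2210.09547.

[ZT] P. Zograf, L. Takhtadzhyan, *On Liouville's equation, accessory parameters, and the geometry of Teichmüller space for Riemann surfaces of genus 0*, Math. USSR-Sb. 60 (1988).
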